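\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{times,amsmath,amssymb,amsthm}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\bmu}{\bar{\mu}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{claim}{Claim}
\newtheorem{definition}{Definition}
\newtheorem{fact}{Fact}

\title{Super-Logarithmic Cell-Probe Lower Bounds for\\ Rewindable ORAM and Updatable PIR}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Oblivious RAM has optimal overhead $\Theta(\log n)$. We prove that logarithmic overhead cannot survive a single rewind. Suppose an array of $n$ words is stored so that two reads issued from the same state do not reveal whether they ask for the same entry. Then the amortized cell-probe cost is $\Omega((\log n/\log\log n)^2)$. This holds even if privacy is only computational, writes are public, and the scheme uses secret keys and a random oracle.

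To our knowledge, this gives the first super-logarithmic lower bounds for rewindable oblivious RAM, for updatable doubly efficient private information retrieval, and for dynamic smooth codes. The attack behind the bound only counts the cells that two reads have in common. We also show that no better bound can be proved for this attack without improving the Katz--Trevisan bound for smooth codes of near-linear length.
\end{abstract}

\section{Introduction}

How many memory accesses does it take to read an array without showing which entry was read? For a client whose state only moves forward, the answer is known. An oblivious RAM (ORAM)~\cite{GO96} for $n$ words needs $\Omega(\log n)$ probes per operation~\cite{LN18}, and $O(\log n)$ probes suffice if one-way functions exist~\cite{AKL20}. In the standard constructions each read uses up some secret randomness and then replaces it. If one state is used for two reads, these constructions reveal whether the reads ask for the same entry.

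States do get reused. A host may roll back a trusted processor, two readers may work without coordinating, or the client may keep no state at all. Two primitives are designed for such settings. \emph{Rewindable ORAM} was introduced by Hamlin, Holmgren, Weiss and Wichs~\cite{HHWW19} as a tool for homomorphic encryption of RAM programs. \emph{Doubly efficient private information retrieval} (DEPIR)~\cite{BIM00,BIPW17,CHR17} was built from Ring-LWE by Lin, Mook and Wichs~\cite{LMW23}. For every constant $\epsilon>0$, their scheme supports queries in polylogarithmic time and database updates in time $O(n^\epsilon)$.

These constructions are far slower than ordinary ORAM. Yet the known lower bounds are at best $\Omega(\log n)$, which leaves open whether privacy under rewinding has any asymptotic price. We show that it does. Our problem is to maintain an array of $n$ entries of $b$ bits under the operations
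\begin{itemize}
\item \texttt{write($i$,$v$)}: set entry $i$ to $v$,
\item \texttt{read($i$)}: return entry $i$.
\end{itemize}
We need very little privacy. Run two reads from the same state, and count the cells probed by both. Call a scheme \emph{$\gamma$-overlap-private} if the expected count changes by at most $\gamma$ when the second read asks for a different entry instead of the same one. Nothing is required of the writes. Sections~\ref{sec:pre} and~\ref{sec:fork} give the formal definitions.

\begin{theorem}[Amortized lower bound under one rewind]\label{thm:main}
Let $n$ be sufficiently large and $b\ge\log n$. Consider a $(1/n)$-overlap-private scheme with word size $w\geq \log n$, at most $\sqrt n$ bits of client memory, amortized write time $t_u$ and amortized read time $t_r$. Then
\[
t_r\ \ge\ \frac1{100}\left\lfloor\frac{\log n}{8\log\beta}\right\rfloor^2,
\qquad\text{where }\beta=\left\lceil w^2(1+t_u+t_r)\right\rceil .
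\]
In particular, if $w$ and $t_u$ are polylogarithmic, then $t_r=\Omega((\log n/\log\log n)^2)$.
\end{theorem}

Overlap privacy follows from the usual security definitions, so we obtain the following.

\begin{corollary}\label{cor:apps}
With entries and cells of $\Theta(\log n)$ bits and at most $\sqrt n$ bits of client memory, each of the following needs $\Omega((\log n/\log\log n)^2)$ amortized probes per operation:
\begin{enumerate}
\item an ORAM that stays secure when it is rewound once to an earlier state, and in particular an any-state rewindable ORAM;
\item an updatable DEPIR scheme, whether unkeyed, public-key or secret-key;
\item a dynamic smooth code, that is, an updatable encoding in which the probability that a read probes a given cell does not depend on the entry requested.
\end{enumerate}
In the first two items, security means that polynomial-time tests have advantage negligible in $n$, and each read is assumed to make at most polynomially many probes.
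\end{corollary}

Together with~\cite{AKL20}, the first item separates rewindable ORAM from ordinary ORAM by a factor of $\log n/(\log\log n)^2$, assuming one-way functions. For one-bit entries we get the same bound under one more assumption. Call a scheme \emph{value-oblivious} if the set of cells that an operation overwrites does not depend on the values written to the array. That set may still depend on the indices and on all of the randomness.

\begin{theorem}[One-bit entries]\label{thm:bits}
For value-oblivious schemes, Theorem~\ref{thm:main} also holds with $b=1$.
\end{theorem}

Our bounds do not match the known constructions, and the true complexity of these primitives may be much higher. For overlap privacy, however, going further would require progress on locally decodable codes. A \emph{smooth code} of locality $\kappa$ lets us recover any message word with at most $\kappa$ probes, and probes each position with a probability that depends neither on the word requested nor on the message.

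\begin{proposition}[From static codes to dynamic schemes]\label{prop:barrier}
Let $w=b=\lceil 3\log n\rceil$ and $\lambda\le n$. Suppose that for every $k=O(n)$ there is a smooth code of locality $\kappa$ that maps $k$ words to at most $\lambda k$ words. Then for every integer $2\le B\le n$ there is a $0$-overlap-private scheme with $O(\log n)$ bits of client memory, $t_u=O(\lambda B\log_B n)$ and $t_r=O(\kappa\log_B n)$.
\end{proposition}

For polylogarithmic $\lambda$, the bound of Katz and Trevisan~\cite{KT00} gives $\kappa=\Omega(\log n/\log\log n)$, and we know of no asymptotic improvement in this range. Taking $B=\lceil\log n\rceil$ shows that if their bound is tight there, then so is Theorem~\ref{thm:main}.

\subsection{Related work and previous techniques}

Larsen and Nielsen~\cite{LN18} proved the $\Omega(\log n)$ bound for ORAM in the cell-probe model. Persiano and Yeo~\cite{PY19,PY23} extended it to differential privacy and to other data structures. These proofs find about $\log n$ time scales and show that each costs a constant number of probes per operation.

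Larsen~\cite{Lar12} obtained $\Omega((\log n/\log\log n)^2)$ for weighted range counting, with no privacy requirement. He combined the epochs of Fredman and Saks~\cite{FS89} with cell sampling~\cite{PTW10}. Weinstein and Yu~\cite{WY16} proved an amortized version of that bound. For Boolean answers, see Larsen, Weinstein and Yu~\cite{LWY18} and the recent work of Ko~\cite{Ko26a,Ko26b}. Larsen, Malkin, Weinstein and Yeo~\cite{LMWY20} proved a $\widetilde\Omega(\log^2 n)$ bound for statistically oblivious near-neighbor search.

\paragraph{Why arrays are different.}
The super-logarithmic bounds above concern problems whose static versions are already hard. An epoch of $k$ updates affects polynomially more than $k$ queries, so a random sample of its cells answers enough of them to reveal too much information. In an array, $k$ writes affect only $k$ queries, and without privacy each takes one probe. The hardness must therefore come from privacy.

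For a static array, the relevant tool is the sampling argument of Katz and Trevisan~\cite{KT00}. The connection between private retrieval and locally decodable codes is developed in~\cite{KT00,BIM00,BIPW17,CHR17}. Codes that also allow local updates were constructed by Chandran, Kanukurthi and Ostrovsky~\cite{CKO14}.

\subsection{Our techniques}

We show that the Katz--Trevisan cost is paid separately in each of $\Omega(\log n/\log\log n)$ epochs. There are three steps.

First, we get statistical information from a test that sees only two reads and has no key. The expected overlap of two reads is the inner product of their vectors of probe probabilities. The gap between ``same entry'' and ``different entry'' is thus a squared distance between these vectors. Extra collisions on some cells cannot be cancelled by missing collisions on others, so all entries have nearly the same probe probabilities.

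Second, we let the many executions of one read play the role that many queries play in~\cite{Lar12}. After we set aside a few heavily probed cells, two executions rarely meet inside an epoch. If reads make few probes into the epoch, a sparse random sample of its cells therefore supports some correct execution for a constant fraction of its entries.

Third, we turn the sample into a short encoding of the epoch. The decoder cannot tell which executions use stale cells, and listing those cells would cost too much. Instead, the encoder names one good execution per entry with about $\frac14\log n$ bits. Short unverified hints serve the same purpose in~\cite{Lar12,WY16}. To handle amortization we interleave reads with writes, as in~\cite{WY16}, and examine a random point in time.

\subsection{Organization}

Section~\ref{sec:pre} fixes the model. Section~\ref{sec:fork} defines overlap privacy and proves its two main consequences. Section~\ref{sec:lb} proves Theorems~\ref{thm:main} and~\ref{thm:bits}. Proposition~\ref{prop:barrier} is proved in Appendix~\ref{app:barrier}.

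\section{Preliminaries}\label{sec:pre}

Logarithms are to base $2$, and $[n]=\{1,\dots,n\}$. All $o(\cdot)$ terms refer to $n\to\infty$ and are uniform over schemes.

\subsection{The Cell-Probe Model}

We use Yao's model~\cite{Yao81} with a private client. The array is initially zero. A \emph{scheme} has a memory of $w$-bit cells with $w$-bit addresses, and a client memory of $m$ bits that persists between operations. It also has a read-only random tape, drawn once, which can hold keys and a random oracle. The initial contents of both memories may depend on the tape. The tape, the client memory and the cells together form the \emph{state}.

Each operation receives fresh coins and probes cells adaptively. A probe reads a cell and may overwrite it. Reads, like writes, may change the cells and the client memory. Only probes are charged.

We require that after every fixed sequence of operations, a read returns the correct value with probability at least $2/3$ over all of the scheme's randomness. The scheme has \emph{amortized times} $t_u$ and $t_r$ if, on every sequence of $n$ writes and $n$ reads, the writes make at most $t_un$ probes in expectation and the reads make at most $t_rn$.

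\subsection{Encoding Arguments}

We use the source coding theorem and Fano's inequality in the following form. Here $h$ is the binary entropy function.

\begin{fact}\label{fact:code}
Let $X$ be uniform on $\{0,1\}^\ell$ and independent of $W$. Let $M$ be a function of $(X,W)$ that, for each value of $W$, ranges over a prefix-free set of strings.
\begin{enumerate}
\item If $(M,W)$ determines $X$, then $\E|M|\ge\ell$.
\item If each bit of $X$ can be guessed from $(M,W)$ with error probability at most $0.4$, then $\E|M|\ge(1-h(0.4))\ell$.
\end{enumerate}
\end{fact}

\section{Forks and Overlap Privacy}\label{sec:fork}

\begin{definition}[Fork]
Let $y$ be an operation sequence and let $i,i'\in[n]$. Run the scheme on $y$, reaching a state $\sigma$. Run \texttt{read($i$)} from $\sigma$, restore $\sigma$, and run \texttt{read($i'$)} with independent fresh coins. Let $P$ and $P'$ be the sets of addresses probed by the two reads, and put $\mathrm{ov}_y(i,i')=\E|P\cap P'|$.
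\end{definition}

\begin{definition}[Overlap privacy]
A scheme is \emph{$\gamma$-overlap-private} if $|\mathrm{ov}_y(i,i)-\mathrm{ov}_y(i,i')|\le\gamma$ for all $i,i'\in[n]$ and all $y$ of length at most $2n$.
\end{definition}

\begin{proof}[Proof of Corollary~\ref{cor:apps} from Theorem~\ref{thm:main}]
Let $K=\mathrm{poly}(n)$ be a power of two that bounds the number of probes in a read. Consider the test that accepts $(P,P')$ with probability $|P\cap P'|/K$. Its advantage in distinguishing the forks $(i,i)$ and $(i,i')$ is $|\mathrm{ov}_y(i,i)-\mathrm{ov}_y(i,i')|/K$. If this advantage is negligible, the scheme is $(1/n)$-overlap-private for large $n$.

An adversary who can rewind an ORAM once can carry out the fork, which gives the first item. For DEPIR, view query generation, the server's answer and decoding together as one read, and put any key on the tape. Queries do not change the state, so two consecutive queries form a fork. The server knows which cells it probes and can run the test. This gives the second item. In the third item, $\mathrm{ov}_y(i,i')$ does not depend on $i$ or $i'$.

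In each case, either $t_u+t_r\ge\log^2 n$ or $\beta$ is polylogarithmic, and the bound follows.
\end{proof}

\subsection{Overlap privacy equalizes probe probabilities}

Fix a state $\sigma$. Let $\mu_i(c)$ be the probability, over the fresh coins, that \texttt{read($i$)} probes cell $c$ when run from $\sigma$. Put $\bmu=\frac1n\sum_{i}\mu_i$. These vectors are functions of $\sigma$. For a set $S$ of cells we write $\mu_i(S)=\sum_{c\in S}\mu_i(c)$, and similarly for $\bmu$.

\begin{lemma}\label{lem:close}
If a scheme is $\gamma$-overlap-private and $\sigma$ is its state after a sequence $y$ of length at most $2n$, then $\E\|\mu_i-\bmu\|_2^2\le2\gamma$ for every $i$.
\end{lemma}

\begin{proof}
Given $\sigma$, the two reads of a fork are independent. Hence $\mathrm{ov}_y(i,i')=\E\langle\mu_i,\mu_{i'}\rangle$, and
\[
\E\|\mu_i-\mu_{i'}\|_2^2=\bigl(\mathrm{ov}_y(i,i)-\mathrm{ov}_y(i,i')\bigr)+\bigl(\mathrm{ov}_y(i',i')-\mathrm{ov}_y(i',i)\bigr)\le2\gamma .
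\]
Average over $i'$ and use convexity of the squared norm.
\end{proof}

\subsection{Smooth reads survive sampling}

The next lemma is a second-moment form of the sampling step in~\cite{KT00}. In our application, $T$ is the set of lightly probed cells of one epoch that a read visits.

\begin{lemma}\label{lem:sample}
Let $T$ be a random subset of a finite set $\Omega$, with $\Pr[c\in T]\le\eta$ for every $c\in\Omega$. Let $\cG$ be an event on which $|T|\le q$. For $0<p\le1$ and $C\subseteq\Omega$, define
\[
Y(C)=\E\left[\one_{\cG}\cdot p^{-|T|}\cdot\one_{T\subseteq C}\right].
\]
If $C$ contains each element of $\Omega$ independently with probability $p$, then
\[
\E_C\,Y(C)=\Pr[\cG]\qquad\text{and}\qquad\Var_C\,Y(C)\le q\eta p^{-q}.
\]
\end{lemma}

\begin{proof}
The first statement holds because a fixed set $T$ lies in $C$ with probability $p^{|T|}$. For the second, let $(T',\cG')$ be an independent copy of $(T,\cG)$. Then
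\[
\E_C\,Y(C)^2=\E\left[\one_{\cG}\one_{\cG'}\,p^{-|T\cap T'|}\right]
\le\Pr[\cG]^2+p^{-q}\Pr[\cG\text{ and }T\cap T'\ne\emptyset].
\]
For each fixed $T$ of size at most $q$, the set $T'$ meets $T$ with probability at most $q\eta$.
\end{proof}

\section{The Amortized Cell-Probe Complexity of Overlap-Private Arrays}\label{sec:lb}

Fix a scheme that satisfies the hypotheses of Theorem~\ref{thm:main} or of Theorem~\ref{thm:bits}. Set
\[
t=1+t_u+t_r,\qquad \beta=\lceil w^2t\rceil,\qquad q=\left\lfloor\frac{\log n}{8\log\beta}\right\rfloor .
\]
We must prove $t_r\ge q^2/100$, so we may assume $q\ge1$. Then $t\le\beta\le\beta^q\le n^{1/8}$.

\paragraph{Plan.}
We divide the past into $q$ epochs and show that a random read probes $\Omega(q)$ cells from each. If this fails for some epoch, we build a very short sketch of that epoch (Section~\ref{sec:sketch}). We then show that the sketch supports many correct executions of reads (Section~\ref{sec:survive}). This compresses the random values written in the epoch, which is impossible (Sections~\ref{sec:words} and~\ref{sec:bits}).

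\paragraph{Hard distribution.}
There are $n$ rounds. Round $r$ consists of \texttt{read($a_r$)} followed by \texttt{write($r$,$V_r$)}. The indices $a_r\in[n]$ and the values $V_r\in\{0,1\}^b$ are independent and uniform. Choose $s$ uniformly from $\{\lfloor n/2\rfloor+1,\dots,n\}$, independently of everything else. Let $\sigma$ be the state at the start of round $s$. From now on, $\mu_i$ and $\bmu$ refer to this state.

\paragraph{Epochs.}
Let $k_j=\lceil\sqrt n\rceil\beta^j$, so that $k_q\le2n^{5/8}<n/2$. For $1\le j\le q$, \emph{epoch $j$} consists of the rounds $s-k_j,\dots,s-k_{j-1}-1$. Let $S_j$ be the set of cells whose last overwrite before round $s$ took place in epoch $j$. These sets are disjoint. Let $U_j$ be the set of cells overwritten in rounds $s-k_{j-1},\dots,s-1$.

The $n$ rounds make at most $tn$ probes in expectation. For $\ell\le k_q$, a fixed round is among the $\ell$ rounds just before $s$ with probability at most $2\ell/n$. Therefore
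\begin{equation}\label{eq:sizes}
\E|S_j|\le2tk_j\qquad\text{and}\qquad\E|U_j|\le2tk_{j-1}=2tk_j/\beta .
\end{equation}

\begin{lemma}[Each epoch is expensive]\label{lem:epoch}
For every $1\le j\le q$, we have $\E[\bmu(S_j)]\ge q/50$.
\end{lemma}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:bits} from Lemma~\ref{lem:epoch}]
The index $a_s$ is uniform and independent of $\sigma$, and the sets $S_j$ are disjoint. So the read in round $s$ makes at least $\sum_j\E[\bmu(S_j)]\ge q^2/50$ probes in expectation. Since $s$ is uniform on at least $n/2$ rounds, this expectation is at most $2t_r$.
\end{proof}

It remains to prove Lemma~\ref{lem:epoch}. Fix $j$, write $S=S_j$ and $U=U_j$, and suppose for a contradiction that
\begin{equation}\label{eq:assume}
\E[\bmu(S)]<q/50 .
\end{equation}
The epoch has $k=k_j-k_{j-1}\ge k_j/2$ rounds. Let $X$ be the list of the $k$ values written in it. By an \emph{entry of the epoch} we mean an index $i=s-d$ for a fixed $d\in\{k_{j-1}+1,\dots,k_j\}$. At the start of round $s$, the correct answer to \texttt{read($i$)} is $V_i$.

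\subsection{A short sketch of an epoch}\label{sec:sketch}

Set $p=1/\beta$ and $\theta=n^{-1/4}$. Let $Z$ be a random set that contains each address independently with probability $p$. Define the \emph{heavy} cells and the \emph{sampled} cells by
\[
H=\{c\in S:\bmu(c)>\theta\}\qquad\text{and}\qquad C=Z\cap(S\setminus H).
\]
The \emph{sketch} consists of the client memory in $\sigma$ and the addresses and contents in $\sigma$ of all cells in $U\cup H\cup C$. Each listed cell is preceded by two bits that say which of the three sets it belongs to. The fourth two-bit pattern ends the list.

\begin{claim}\label{cl:length}
The expected length of the sketch is $o(k)$.
\end{claim}

\begin{proof}
Each listed cell costs $2w+2\le3w$ bits. By~\eqref{eq:sizes}, both $\E|U|$ and $\E|C|$ are at most $2tk_j/\beta$. Since $|H|\le\bmu(S)/\theta$, assumption~\eqref{eq:assume} gives $\E|H|\le qn^{1/4}$. The expected length is thus at most
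\[
\sqrt n+2+\frac{12wtk_j}{\beta}+3wqn^{1/4}.
\]
We have $\beta\ge w^2t$, $k_j\ge w^2\sqrt n$ and $q\le n^{1/4}$, so this is $O(k_j/w)$. Finally, $w\ge\log n$ and $k\ge k_j/2$.
\end{proof}

The decoder's side information $W$ consists of:
\begin{itemize}
\item the time $s$, all read indices, and all values outside the epoch;
\item the tape, and the fresh coins used before round $s$;
\item the set $Z$, and a list of $\lceil n^{1/4}\rceil$ further independent coin strings.
\end{itemize}
This information is independent of $X$, and the sketch is a function of $(X,W)$.

From $W$ the decoder can compute the cells at the start of the epoch. It replaces the listed cells by their contents in the sketch, and takes the client memory from the sketch. Call the resulting state $\hat\sigma$. Every cell overwritten since the start of the epoch lies in $S\cup U$. So $\hat\sigma$ agrees with $\sigma$ except possibly on $S\setminus(H\cup C)$.

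For an execution of a read from $\sigma$, let $T$ be the set of cells of $S\setminus H$ that it probes. We have shown the following.
\begin{equation}\label{eq:sim}
\text{If $T\subseteq C$, then the execution from $\hat\sigma$ with the same coins is identical.}
\end{equation}

\subsection{Executions supported by the sketch}\label{sec:survive}

Let $i$ be an entry of the epoch and let $v$ be a value. For an execution of \texttt{read($i$)} from $\sigma$, let $\cG_v$ be the event that it returns $v$ and has $|T|\le q$. Define
\[
g_{i,v}=\Pr[\cG_v]\qquad\text{and}\qquad
Y_{i,v}=\E\left[\one_{\cG_v}\cdot p^{-|T|}\cdot\one_{T\subseteq C}\right],
\]
where the probability and the expectation are over the coins of this one execution only. Both quantities are random variables determined by $(X,W)$.

\begin{claim}\label{cl:estimate}
For every entry $i$ of the epoch:
\begin{enumerate}
\item $\E[g_{i,V_i}]\ge0.64$;
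\item if $v=V_i$, or if $b=1$ and $v=1-V_i$, then $\Pr\bigl[\,|Y_{i,v}-g_{i,v}|>0.01\,\bigr]=o(1)$.
\end{enumerate}
\end{claim}

\begin{proof}
The index $i$ and the operations before round $s$ are independent of the scheme's randomness. So the correctness guarantee and Lemma~\ref{lem:close} apply after averaging over them. In particular, $\E\|\mu_i-\bmu\|_2^2\le2/n$.

For the first part, Cauchy--Schwarz, \eqref{eq:sizes} and~\eqref{eq:assume} give
\[
\E[\mu_i(S)]\le\E[\bmu(S)]+\E\left[\sqrt{|S|}\cdot\|\mu_i-\bmu\|_2\right]
\le\frac q{50}+\sqrt{\frac{4tk_j}{n}}=\frac q{50}+o(1),
\]
because $tk_j\le2n^{3/4}$. By Markov's inequality, $|T|>q$ has overall probability at most $1/50+o(1)$. The read is correct with probability at least $2/3$. Hence $\E[g_{i,V_i}]\ge2/3-1/50-o(1)\ge0.64$.

For the second part, Markov's inequality gives
\[
\Pr\bigl[\|\mu_i-\bmu\|_2>\theta\bigr]\le\frac{2}{n\theta^2}=o(1).
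\]
Condition on all randomness except $Z$, and suppose that $\|\mu_i-\bmu\|_2\le\theta$. Then $\mu_i(c)\le2\theta$ for every $c\in S\setminus H$. Apply Lemma~\ref{lem:sample} with $\Omega=S\setminus H$ and $\eta=2\theta$. Over the choice of $Z$, the variable $Y_{i,v}$ has mean $g_{i,v}$ and variance at most
\[
2q\theta\beta^q\le2qn^{-1/8}=o(1).
\]
Chebyshev's inequality completes the proof.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:epoch} for long entries}\label{sec:words}

Assume $b\ge\log n$. Call a coin string \emph{good for $i$} if \texttt{read($i$)}, run from $\sigma$ with these coins, returns $V_i$ and has $T\subseteq C$.

\begin{claim}\label{cl:good}
For every entry $i$ of the epoch, with probability at least $1/2$ the list in $W$ contains a string that is good for $i$.
\end{claim}

\begin{proof}
We have $g_{i,V_i}\le1$ and $\E[g_{i,V_i}]\ge0.64$. So $g_{i,V_i}\ge1/4$ with probability at least $(0.64-0.25)/0.75=0.52$. By Claim~\ref{cl:estimate}, $Y_{i,V_i}\ge0.24$ with probability at least $0.52-o(1)$.

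When this happens, a random string is good with probability at least $p^qY_{i,V_i}\ge n^{-1/8}/5$. The strings in the list are independent of $\sigma$, $C$ and the values. Hence none of them is good with probability at most $\exp(-n^{1/8}/5)=o(1)$.
\end{proof}

\paragraph{Encoding.}
Write down the sketch. Then, for each entry $i$ of the epoch, write one bit that says whether the list contains a good string for $i$. If it does, write the position of the first good string, using a fixed length of at most $\frac14\log n+2\le b/4+2$ bits. Otherwise write $V_i$.

\paragraph{Decoding.}
Construct $\hat\sigma$. For each entry that comes with a position, run \texttt{read($i$)} from $\hat\sigma$ with the indicated coins. By~\eqref{eq:sim}, the result is $V_i$. All other values appear explicitly.

\paragraph{Analysis.}
The code is prefix-free. By Claims~\ref{cl:length} and~\ref{cl:good}, its expected length is at most
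\[
o(k)+k\left(1+\frac12\left(\frac b4+2\right)+\frac b2\right)=\left(\frac58+o(1)\right)kb .
\]
This contradicts the first part of Fact~\ref{fact:code}. So~\eqref{eq:assume} is false, and Theorem~\ref{thm:main} is proved.\qed

\subsection{Proof of Lemma~\ref{lem:epoch} for one-bit entries}\label{sec:bits}

Now let $b=1$ and let the scheme be value-oblivious. Then $W$ determines $S$. The sketch gives $H$ and $C$, so the decoder knows $S\setminus(H\cup C)$.

The decoder can therefore simulate \texttt{read($i$)} on any coins until the execution either ends or reaches this set. Executions that reach it contribute zero to $Y_{i,0}$ and $Y_{i,1}$. For every other execution, the decoder learns both $T$ and the output. It can thus compute $Y_{i,0}$ and $Y_{i,1}$ from $W$ and the sketch alone.

Let $D$ be the point of $[-1,1]$ closest to $Y_{i,1}-Y_{i,0}$. The decoder guesses $V_i=1$ with probability $(1+D)/2$. By Claim~\ref{cl:estimate}, with probability $1-o(1)$ we have $|D-(g_{i,1}-g_{i,0})|\le0.02$. The same claim and the correctness guarantee give
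\[
\E[g_{i,V_i}-g_{i,1-V_i}]\ge0.64-\tfrac13>0.3 .
\]
So the guess is right with probability at least $\frac12+\frac12(0.3-0.02)-o(1)\ge0.6$.

By the second part of Fact~\ref{fact:code}, the sketch must have expected length at least $(1-h(0.4))k$. This contradicts Claim~\ref{cl:length}, and proves Theorem~\ref{thm:bits}.\qed

\appendix

\section{Proof of Proposition~\ref{prop:barrier}}\label{app:barrier}

We use the logarithmic method~\cite{BS80} with $L=\lceil\log_B n\rceil$ levels, numbered from $0$. Level $\ell$ is a dictionary of index--value pairs with capacity $\min\{B^{\ell+1},n\}$. By~\cite{FKS84}, it can be stored in a table whose size is linear in the capacity, with a constant number $d$ of probes per lookup. We pad each table to a fixed size and each lookup to exactly $d$ probes. Each table is stored twice, once in plain form and once encoded with the smooth code. The client keeps the number of writes modulo $B^L$, and one bit for each level that says whether it is empty.

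On the $u$-th write, let $\ell<L$ be the largest level such that $B^\ell$ divides $u$. Merge the new pair and levels $0,\dots,\ell$ into level $\ell$, keeping the newest value for each index, and mark the lower levels empty. A level $\ell<L-1$ is emptied every $B^{\ell+1}$ writes, and the top level holds at most $n$ distinct indices. So the capacities are respected. Rebuilding level $\ell$ costs $O(\lambda B^{\ell+1})$ probes and happens at most once every $B^\ell$ writes. Hence $t_u=O(\lambda BL)$.

A read looks up its index in every nonempty level, and fetches each of the $d$ table words by an independent run of the decoder. It returns the value from the lowest level that contains the index, or zero if there is none. Hence $t_r=O(\kappa L)$.

Finally, consider a position $c$ of an encoded table. Whatever happened before, each run of the decoder probes $c$ with the same probability $\pi_c$. So the read probes $c$ with probability $1-(1-\pi_c)^d$, independently of the index requested. All the vectors $\mu_i$ are therefore equal, and the scheme is $0$-overlap-private.\qed

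\subsection{What remains open}

Proposition~\ref{prop:barrier} limits only arguments that rely on overlap privacy alone. Full DEPIR security constrains the joint distribution of many reads, and could conceivably give higher bounds.

We also do not know how to remove value-obliviousness from Theorem~\ref{thm:bits}. Without it the decoder cannot recognize executions that use stale cells, and naming a good execution costs more than the one bit it recovers.

\end{document}
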